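# Degree Bounds for Branched Coverings of Projective Space without Positivity of the Cotangent Bundle

Claude

*Autonomous unpublished manuscript*

## Introduction.

Our aim in this note is to show that the topology of a smooth complex projective variety can by itself force its finite maps to projective space to be very singular, and hence to have very large degree.

Let $f:X\to\mathbf P^n$ be a branched covering of degree $d$, with $X$ smooth and irreducible. When $d$ is small, $X$ resembles $\mathbf P^n$. It is simply connected if $d\le n$ ([GL], [FL2, §6]), and it has the rational cohomology of $\mathbf P^n$ in degrees $\le n+1-d$ ([L]). Both statements are empty once $d>n+1$.

Ein, Ilic and Lazarsfeld [EIL] went far beyond this linear range under a positivity hypothesis. With
$$\delta(n)=2^{[\sqrt n]},$$
they proved that $d\ge\delta(n)$ whenever $\Omega^1_X$ is nef. They asked whether a condition on the universal cover, such as being a bounded Stein domain, would give similar bounds. For bounded domains the cotangent bundle is in fact nef, by a theorem of Kratz [Kr]. But Wang [W] showed that a Stein universal cover does not imply nefness, and in that generality we know of no earlier bound better than $d\ge n+1$.

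We shall work with a purely topological condition on a smooth projective variety $X$ of dimension $n$:

**(VUC).** *The universal cover $\widetilde X$ satisfies $H^j_c(\widetilde X,\mathbf Q)=0$ for $j<n$.*

By Poincaré duality this says that $\widetilde X$ has no rational homology above degree $n$. It holds if $X$ is aspherical, and also if $\widetilde X$ is Stein [AF]. The second case includes all smooth varieties finite over an abelian variety, and all those whose fundamental group is large and linear over $\mathbf C$ [EKPR].

By the *corank* of a map $f$ at $x$ we mean $\dim\ker df_x$.

**Theorem A.** *Let $X$ be a smooth projective variety of dimension $n$ satisfying (VUC), and let $f:X\to\mathbf P^{n+e}$ be a finite morphism. If $i(i+e)\le n$, then $f$ has corank at least $i$ at some point. Consequently every branched covering $X\to\mathbf P^n$, and every projective embedding of $X$, has degree at least $\delta(n)$.*

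Thus the question of [EIL] has an affirmative answer, with the same bound, for all Stein universal covers and for all aspherical varieties. The inequality $i(i+e)\le n$ is best possible.

The method also gives information about arbitrary coverings, for degrees up to roughly $2^{\sqrt n}$. The first result of this kind is a theorem of Barth type in which the loss $d-1$ of [L] is replaced by about $(\log_2d)^2$. The price is one hypothesis in logarithmic degree, which is evidently necessary.

**Theorem B.** *Let $f:X\to\mathbf P^n$ be a branched covering of degree $d\ge2$, with $X$ smooth and irreducible. Put $k=[\log_2d]$, and assume that $n\ge k(k+7)$. If every rational class of type $(k,k)$ on $X$ is pulled back from $\mathbf P^n$, then*
$$f^*:H^j(\mathbf P^n,\mathbf Q)\longrightarrow H^j(X,\mathbf Q)$$
*is an isomorphism for all $j\le n-k(k+1)$.*

The second restricts the morphisms that such a covering can admit.

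**Theorem C.** *Let $f:X\to\mathbf P^n$ be a branched covering, with $X$ smooth and irreducible, and let $a:X\to Z$ be a morphism onto a projective variety of dimension $m$.*

*(i) One has $\deg f\ge\min\{2^m,\ \delta(n-m)\}$.*

*(ii) If $Z$ has a Galois covering which is a Stein space, then $\deg f\ge\min\{2^m,\ \delta([n/2])\}$. If in addition $m=n$, then $\deg f\ge\delta(n)/2$.*

For instance, once $n\ge2(1+\log_2d)^2$, a smooth covering of degree $d$ has Albanese dimension at most $\log_2d$.

It was also suggested in [EIL] that $\delta(n)$ should be replaceable by a function exponential in $n$. We do not prove this. What we remove is the positivity hypothesis, and the square root remains.

In [EIL], singular points of $f$ come from the theorem of Fulton and Lazarsfeld [FL1] on degeneracy loci, which needs an ample bundle. We start instead from the locus $S$ where the corank of $f$ takes its largest value $k$. Inside the fibre product $S\times_{\mathbf P}X$, the diagonal is the zero set of a section of the rank $k$ bundle $\ker df$. It therefore supports a Thom class of the very small degree $2k$. A Lefschetz theorem, obtained by Deligne's construction from the connectedness theorem [FL2, §§3, 9], extends this class to $S\times X$. The result is an identity which expresses a multiple of the diagonal of $X$ through cohomology of degree $\le2k$. For $k=0$ one recovers ideas of Fulton and Hansen [FH], and of Hartshorne's proof of Barth's theorem [B], [H].

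The identity and Theorem A are established in §1. Theorems B and C are deduced in §2.

## §1. Proof of Theorem A.

Throughout, $X$ is a smooth irreducible complex projective variety of dimension $n$, and
$$f:X\longrightarrow\mathbf P=\mathbf P^N,\qquad N=n+e,$$
is a finite morphism. We write $h$ for the pull-back of the hyperplane class, and $S_i(f)$ for the locus where $f$ has corank $\ge i$. Cohomology has rational coefficients unless others are indicated.

The passage from coranks to degrees is provided by [EIL, Lemma 1.1]:

**Lemma 1.1.** *If $e=0$ and $f$ has corank $k$ at some point, then $\deg f\ge2^k$.* ∎

The only positivity we use is that of projective space.

**Lemma 1.2.** *Let $T\subset X$ be an irreducible subvariety, and let $C$ be a quotient bundle of $f^*T\mathbf P|_T$ of rank $r\le\dim T$. Then $c_r(C)\cap[T]-h^r\cap[T]$ is the class of an effective (possibly zero) cycle. In particular $c_r(C)\neq0$.*

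*Proof.* The bundle $C(-1)$ is globally generated, so each class $c_j(C(-1))\cap[T]$ is effective [F, Example 12.1.7]. Now use $c_r(C)=\sum_jc_j(C(-1))\,h^{r-j}$. ∎

Let us say that a non-empty Zariski closed subset $S\subset X$ has **type $(k,c)$** if

- $f$ has corank exactly $k$ at every point of $S$, and
- $S$ is locally the zero set of $c$ regular functions on $X$.

Every component of such a set has dimension $\ge n-c$. On $S$ the kernel $K$ and the cokernel $C$ of $df$ are vector bundles, of ranks $k$ and $k+e$.

Near a point of corank exactly $i$, the locus $S_i(f)$ is defined by the $i(i+e)$ entries of a Schur complement in the Jacobian matrix. So if $k$ is the maximal corank of $f$, then $S_k(f)$ has type $(k,k(k+e))$.

Fix $S$ of type $(k,c)$, and put
$$Q=S\times_{\mathbf P}X\subset S\times X .$$
Let $\Delta_S\subset Q$ be the diagonal copy of $S$, and let $h_1,h_2\in H^2(S\times X)$ be the pull-backs of $h$ from the two factors.

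The open set
$$V=\{[v:v']\in\mathbf P^{2N+1}\mid v\ne0,\ v'\ne0\}$$
is a $\mathbf C^*$-bundle over $\mathbf P\times\mathbf P$. It contains the linear space $\Lambda=\{[v:v]\}$, which maps isomorphically onto the diagonal. Let $J\to S\times X$ be the pull-back of this bundle. Its Chern class is $\pm(h_1-h_2)$. The natural map $J\to V$ is finite, and we identify $Q$ with the preimage of $\Lambda$ in $J$.

We need a Lefschetz theorem for $Q\subset J$ with coefficients of infinite rank, so we recall the relevant facts. Let $\mathcal G$ be a bounded complex of sheaves of $\mathbf Q$-vector spaces whose cohomology sheaves are locally constant, of any rank, along the strata of a Whitney stratification. Say that $\mathcal G$ has *depth $\ge r$* if, for each stratum $T$, the complex $i_T^!\mathcal G$ has no cohomology in degrees $<r-\dim T$. This is the condition $\mathcal G\in{}^pD^{\ge r}$. The following are standard (see [KS, §§10.2–10.3] and [MS]).

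(a) A local system on a subset of a smooth $r$-fold which is locally the zero set of $c$ functions has depth $\ge r-c$.

(b) Derived direct image under a finite morphism or a Zariski open immersion does not decrease depth.

(c) If $\mathcal G$ has depth $\ge r$ on a Stein space $U$ of bounded embedding dimension, then $H^j_c(U,\mathcal G)=0$ for $j<r$.

**Lemma 1.3.** *For every local system $\mathcal L$ of $\mathbf Q$-vector spaces on $J$, the restriction $H^j(J,\mathcal L)\to H^j(Q,\mathcal L)$ is bijective for $j<n-e-c$.*

*Proof.* The space $J$ is locally the zero set of $c$ functions in a smooth variety of dimension $2n+1$, namely the corresponding bundle over $X\times X$. Let $\mathcal G$ be the derived direct image of $\mathcal L$ on $\mathbf P^{2N+1}$. By (a) and (b) it has depth $\ge2n+1-c$. Since $J$ is finite over the neighbourhood $V$ of $\Lambda$, the map in the statement is the restriction
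$$H^j(\mathbf P^{2N+1},\mathcal G)\longrightarrow H^j(\Lambda,\mathcal G).$$
The complement of $\Lambda$ is a union of $N+1$ affine open sets. So (c) and the Mayer–Vietoris spectral sequence give
$$H^j_c(\mathbf P^{2N+1}\setminus\Lambda,\mathcal G)=0\qquad\text{for } j<(2n+1-c)-N=n+1-e-c .$$
The lemma follows from the long exact sequence of the pair. ∎

Here is the main construction. We write $[\Delta]\in H^{2n}(S\times X)$ for the restriction of the class of the diagonal of $X\times X$.

**Lemma 1.4.** *There is a class $\tau\in H^{2k}(Q,\,Q\setminus\Delta_S)$ with the following property. If $w\in H^{2k}(S\times X)$ restricts to the image of $\tau$ in $H^{2k}(Q)$, then*
$$w\cdot\sum_{j=0}^Nh_1^j\,h_2^{N-j}\;=\;pr_1^*\,c_{k+e}(C)\cdot[\Delta]. \tag{$*$}$$

*Proof.* Choose Hermitian metrics on $X$ and $\mathbf P$. The map $v\mapsto(x,\exp_xv)$ identifies a disc bundle of small radius in $TX|_S$ with a neighbourhood $B$ of $\Delta_S$ in $S\times X$. For $v\in B$ lying over $x\in S$, set
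$$\Phi(v)=\exp_{f(x)}^{-1}f(\exp_xv)\in T_{f(x)}\mathbf P .$$
Then $Q\cap B=\Phi^{-1}(0)$. Moreover $\Phi(v)=df(v)+O(|v|^2)$, uniformly on the compact set $S$.

Let $\kappa:TX|_S\to K$ be the orthogonal projection. The map of complex vector bundles
$$(\kappa,df):TX|_S\longrightarrow K\oplus f^*T\mathbf P|_S$$
is injective, with cokernel $C$. So after shrinking $B$, none of the maps
$$\bigl(\kappa,\ (1-t)\Phi+t\,df\bigr),\qquad0\le t\le1, \tag{1}$$
vanishes off the zero section. Taking $t=0$, we see that $\kappa$ vanishes on $Q\cap B$ exactly along $\Delta_S$. We define $\tau$ to be the restriction to $Q\cap B$ of $\kappa^*\mathrm{Th}(K)$, where $\mathrm{Th}$ denotes the Thom class. By excision it lies in $H^{2k}(Q,Q\setminus\Delta_S)$.

Let $u\in H^{2N}(S\times X,\ (S\times X)\setminus Q)$ be the pull-back of the class of the diagonal of $\mathbf P\times\mathbf P$, taken with supports. Its image in $H^{2N}(S\times X)$ is $\sum h_1^jh_2^{N-j}$, and its restriction to $B$ is $\Phi^*\mathrm{Th}(f^*T\mathbf P)$. View $\tau$ and $u$ as morphisms
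$$\mathbf Q_{\Delta_S}\to\mathbf Q_Q[2k],\qquad\mathbf Q_Q\to\mathbf Q_{S\times X}[2N]$$
in the derived category of sheaves on $S\times X$. Their composite is a class $\tau\cdot u$ with supports in $\Delta_S$, and so it may be computed on $B$. There it is the pull-back of $\mathrm{Th}(K\oplus f^*T\mathbf P)$ under $(\kappa,\Phi)$. By the homotopy (1) we may replace $\Phi$ by $df$, and we find
$$\tau\cdot u=c_{k+e}(C)\cdot\mathrm{Th}(TX|_S).$$
Now forget supports. The right side becomes the right side of $(*)$. The left side becomes the left side of $(*)$, because $\tau$ and $w$ have the same image in $H^{2k}(Q)$. ∎

All three theorems rest on the next statement. Galois coverings are allowed to be disconnected.

**Proposition 1.5.** *Let $S$ have type $(k,c)$, and assume that*
$$c+e+2k<n .$$
*Let $T$ be an irreducible component of $S$, and let $\sigma\in H^*(X)$ be the Poincaré dual of $c_{k+e}(C)\cap[T]$. Then $\sigma$ is a non-zero effective class, and the following hold.*

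*(i) $\sigma\cdot H^*(X)\subset\mathbf Q[h]\cdot H^{\le2k}(X)$.*

*(ii) Let $\rho:\widetilde X\to X$ be a Galois covering space, and let $U\subset X$ be a Zariski open set such that $H^j(U,\rho_!\mathbf Q)=0$ for $j\le2k$. Then $\sigma|_U=0$.*

*Proof.* Since $\dim T\ge n-c>k+e$, Lemma 1.2 shows that $\sigma$ is effective and non-zero.

We first produce a class $w$ as in Lemma 1.4. By Lemma 1.3, the image of $\tau$ in $H^{2k}(Q)$ extends uniquely to $J$. Next, multiplication by $h_1-h_2$ is injective on $H^{2k-1}(S\times X)$. Indeed, given a non-zero class, consider its non-zero Künneth component of highest degree in the factor $X$. That degree is less than $n$, so by the hard Lefschetz theorem on $X$ this component is not killed by $h_2$, and no other term of the product can cancel the result. The Gysin sequence now shows that $H^{2k}(S\times X)\to H^{2k}(J)$ is surjective. So $w$ exists, and $(*)$ holds.

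For $\alpha\in H^*(X)$, take the slant product of $(*)$ with $\alpha\cap[T]\in H_*(S)$. The right side gives $\pm\sigma\alpha$. The left side gives a linear combination of classes $v\,h^j$, where $v$ runs through the second Künneth factors of $w$. These have degree $\le2k$, which proves (i).

For (ii), let $\Gamma$ be the group of $\rho$. Consider the covering
$$q:(\widetilde X\times\widetilde X)/\Gamma\longrightarrow X\times X$$
and the local system $\mathcal L=q_!\mathbf Q$. Summation over the fibres defines a map $\epsilon:\mathcal L\to\mathbf Q$. The diagonal lifts to this covering, so near the diagonal $\mathcal L$ has a section mapping to $1$ under $\epsilon$. Since $\tau$ is supported on $\Delta_S$, it is the image under $\epsilon$ of a class in $H^{2k}(Q,Q\setminus\Delta_S;\mathcal L)$. By Lemma 1.3, the image of that class in $H^{2k}(Q,\mathcal L)$ extends to a class
$$\widetilde\tau\in H^{2k}(J,\mathcal L).$$
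By the uniqueness in the same lemma, $\epsilon(\widetilde\tau)$ is the pull-back of $w$.

On each slice $\{x\}\times U$ we have $\mathcal L\cong\rho_!\mathbf Q$. The Leray spectral sequence over $S$ therefore gives $H^j(S\times U,\mathcal L)=0$ for $j\le2k$. By the Gysin sequence the same vanishing holds on $J|_{S\times U}$. Hence $\widetilde\tau$, and with it the pull-back of $w$, is zero on $J|_{S\times U}$. This means that $w|_{S\times U}$ is a multiple of $h_1-h_2$. But
$$(h_1-h_2)\sum_{j=0}^Nh_1^jh_2^{N-j}=h_1^{N+1}-h_2^{N+1}=0 .$$
So both sides of $(*)$ vanish on $S\times U$. Taking the slant product with $[T]$ gives $\sigma|_U=0$. ∎

We can now give the

*Proof of Theorem A.* Let $k$ be the maximal corank of $f$, and suppose that $k<i$. The set $S=S_k(f)$ has type $(k,c)$ with $c=k(k+e)$, and
$$c+e+2k=(k+1)(k+1+e)-1<i(i+e)\le n .$$
So Proposition 1.5 applies. Let $\rho$ be the universal covering. Since $X$ is compact and $2k<n$, Property (VUC) gives
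$$H^j(X,\rho_!\mathbf Q)=H^j_c(\widetilde X)=0\qquad\text{for } j\le2k .$$
Part (ii) with $U=X$ now says that $\sigma=0$, a contradiction.

When $e=0$ we may take $i=[\sqrt n]$, and Lemma 1.1 gives $\deg f\ge\delta(n)$. The statement about embeddings follows by general projection to $\mathbf P^n$. ∎

**Remark.** The proof uses the vanishing of $H^j_c(\widetilde X)$ only for $j\le2i-2$. The range $i(i+e)\le n$ cannot be enlarged for any $X$. Indeed, if $f$ is a general linear projection of an embedding of $X$, then $S_i(f)$ is the preimage under the Gauss map of a general Schubert variety of codimension $i(i+e)$. By Kleiman's transversality theorem it is empty when $i(i+e)>n$.

For an example beyond the reach of [EIL], let $X$ be a double cover of an abelian variety of dimension $n\ge2$, branched along a smooth ample divisor. Its universal cover is Stein. If $R$ is the ramification divisor, then $\Omega^1_X|_R$ has the negative quotient $\mathcal O_R(-R)$, so $\Omega^1_X$ is not nef.

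## §2. Applications and Variants.

We turn first to the cohomology of $X$, with no hypothesis on the universal cover. Write $P^j\subset H^j(X)$ for the primitive cohomology with respect to $h$, and set
$$M_k=\mathbf Q[h]\cdot H^{\le2k}(X)=\bigoplus_{j\le2k}\mathbf Q[h]\cdot P^j .$$

**Proposition 2.1.** *Suppose that $f$ has corank $\le k$ everywhere. Put $\gamma=(k+1)(k+e)$, and assume that $n>\gamma+k$. Then there is a non-zero effective class $\sigma\in H^{2\gamma}(X)$ such that*
$$\sigma\cdot H^*(X)\subset M_k .$$
*In particular $\sigma$ annihilates every primitive class of degree greater than $2k$.*

*Proof.* Let $k_0\le k$ be the maximal corank. The inequality $n>\gamma+k$ says that $n\ge(k+1)(k+1+e)$, so Proposition 1.5 applies to $S_{k_0}(f)$. It provides a non-zero effective class of codimension at most $k_0(k_0+e)+k_0+e\le\gamma$, which generates an ideal contained in $M_k$. Multiplying by a power of $h$ gives $\sigma$.

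A primitive class $\alpha$ of degree $>2k$ is orthogonal to $M_k$. So $\int\alpha\sigma y=0$ for all $y\in H^*(X)$, and hence $\alpha\sigma=0$. ∎

**Corollary 2.2.** *Suppose that $f$ has corank $\le k$ everywhere, where $k\ge1$, and that $n\ge\gamma+6k$. If every rational class of type $(k,k)$ on $X$ is a multiple of $h^k$, then $H^j(\mathbf P)\to H^j(X)$ is an isomorphism for $j\le n-\gamma$.*

*Proof.* By the hard Lefschetz theorem, the hypothesis implies that $P^j$ contains no non-zero Hodge class for $0<j\le2k$. The Lefschetz components of the Hodge class $\sigma\in M_k$ are Hodge classes. So $\sigma$ is a non-zero multiple of $h^\gamma$. Since $h^\gamma$ is injective on $P^j$ for $j\le n-\gamma$, Proposition 2.1 gives
$$P^j=0\qquad\text{for } 2k<j\le n-\gamma . \tag{2}$$

It remains to prove that $A=\bigoplus_{j\le2k}P^j$ reduces to $P^0=\mathbf Q$. By (2), $H^*(X)$ agrees with $\mathbf Q[h]\otimes A$ in degrees $\le6k$. We define a product on $A$ by taking the Lefschetz decomposition of the cup product and setting $h=1$. It is associative, because triple products have degree $\le6k$, and it is commutative up to the usual signs. Give classes of Hodge type $(p,q)$ the *grade* $p-q$. This makes $A_{\mathbf C}$ a graded algebra.

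Let $\lambda:A\to P^0=\mathbf Q$ be the projection. The pairing $\lambda(\alpha\beta)$ is non-degenerate. Indeed, the spaces $P^j$ are mutually orthogonal for it, and on $P^j$ it is a non-zero multiple of $\int\alpha\beta h^{n-j}$.

Let $t(\alpha)$ be the trace of multiplication by $\alpha$ on $A$. There is a unique $\varepsilon\in A$ with $t(\alpha)=\lambda(\varepsilon\alpha)$ for all $\alpha$. Both $t$ and $\lambda$ vanish on elements of non-zero grade, so $\varepsilon$ has grade zero. Its components are therefore primitive Hodge classes, and so $\varepsilon\in\mathbf Q$. Evaluating at $1$, we get
$$t=(\dim A)\cdot\lambda .$$

Now suppose that $\alpha\in A_{\mathbf C}$ is homogeneous of non-zero grade. Then $\alpha$ is nilpotent, and so is $\alpha\beta$ for every homogeneous $\beta$. Hence $t(\alpha\beta)=0$, so $\lambda(\alpha\beta)=0$ for all $\beta$, and $\alpha=0$. Thus $A$ consists entirely of Hodge classes, and $A=\mathbf Q$. ∎

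*Proof of Theorem B.* By Lemma 1.1, $f$ has corank $\le k=[\log_2d]$ everywhere. Apply Corollary 2.2 with $e=0$ and $\gamma=k(k+1)$. ∎

For the rest of this section $e=0$, and $a:X\to Z$ is a morphism onto a projective variety of dimension $m$. The next result uses no topology.

**Proposition 2.3.** *If $f$ has corank $\le k$ everywhere, then either $m\le k$ or $n-m<(k+1)^2$.*

*Proof.* Assume that $m>k$. Let $F=a^{-1}(z)$ be a general fibre. It is smooth of pure dimension $n-m$, and every non-zero $\eta\in T_z^*Z$ defines a nowhere vanishing section of $\Omega^1_X|_F$. Let $i\le k$ be the largest corank of $f$ at a point of $F$. Then $S=S_i(f)\cap F$ is locally the zero set of $i^2$ functions on $F$, and $K=\ker df$ is a bundle of rank $i$ on $S$.

Pick $x\in S$. Since $m>i$, we can choose $\eta\ne0$ vanishing on $K_x$. Let $T\subset S$ be an irreducible component of the zero set of $\eta|_K$. Then
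$$\dim T\ge n-m-i^2-i .$$
On $T$ we have $K\subset\ker\eta$. So
$$C'=f^*T\mathbf P^n\big/df(\ker\eta)$$
is a vector bundle of rank $i+1$ on $T$, and it contains the sub-bundle
$$df(TX)/df(\ker\eta)\cong TX/\ker\eta\cong\mathcal O_T .$$
Therefore $c_{i+1}(C')=0$, and Lemma 1.2 forces $\dim T\le i$. It follows that $n-m\le i^2+2i<(k+1)^2$. ∎

Suppose now that $Z$ has a Stein Galois covering $\pi:\widetilde Z\to Z$, and let $\rho:\widetilde X\to X$ be its pull-back. Because $a$ may contract subvarieties, $\widetilde X$ can have compactly supported cohomology in low degree. This disappears once we remove the preimage of a small subset of $Z$.

**Lemma 2.4.** *For every $r\ge0$ there is a closed algebraic subset $Z'\subset Z$ of dimension $\le r$ such that $U=X\setminus a^{-1}(Z')$ satisfies $H^j(U,\rho_!\mathbf Q)=0$ for $j\le r$.*

*Proof.* Choose an algebraic Whitney stratification of $Z$ for which $Ra_*\mathbf Q$ is constructible. Let $Z'$ be the union of the strata of dimension $\le r$, and let $\iota:Z\setminus Z'\to Z$ be the inclusion. Put
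$$\mathcal G=R\iota_*\,\iota^*Ra_*\mathbf Q .$$
For a stratum $T\subset Z'$ we have $i_T^!\mathcal G=0$. For any other stratum, $\dim T\ge r+1$ and $i_T^!\mathcal G$ has no cohomology in negative degrees. So $\mathcal G$ has depth $\ge r+1$.

Direct images of algebraically constructible complexes commute with tensoring by a local system of any rank on the target, since the local topology is of finite type. Therefore
$$H^j(U,\rho_!\mathbf Q)=H^j(Z,\mathcal G\otimes\pi_!\mathbf Q)=H^j_c(\widetilde Z,\pi^*\mathcal G).$$
This group vanishes for $j\le r$ by (c). ∎

**Proposition 2.5.** *Suppose that $Z$ has a Stein Galois covering, that $f$ has corank $\le k$ everywhere, and that $n\ge(k+1)^2+k$. Then $m<(k+1)^2$.*

*Proof.* Fix a projective embedding of $Z$, and let $\theta\in H^2(X)$ be the pull-back of the hyperplane class. We prove by descending induction on $i$ that
$$\dim a\bigl(S_i(f)\bigr)<(k+1)^2-i^2\qquad(0\le i\le k+1), \tag{3}$$
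where $\dim\emptyset=-1$. The case $i=k+1$ holds by hypothesis, and the case $i=0$ is the proposition.

Assume (3) for $i+1$, and put $r=(k+1)^2-(i+1)^2$. If (3) fails for $i$, then
$$\dim a(S_i(f))\ge r+2i+1 .$$
Let $S$ be the intersection of $S_i(f)$ with the preimage of a general linear section of $Z$ of codimension $r$. By the induction hypothesis $S$ misses $S_{i+1}(f)$. So $S$ has type $(i,c)$, with
$$c=i^2+r=(k+1)^2-2i-1 .$$
It has a component $T$ with $\dim a(T)\ge2i+1$, and $s=\dim T$ satisfies $s\ge n-c\ge3i+1$. Since $c+2i<n$, Proposition 1.5 applies. Let $\sigma$ be the class it attaches to $T$.

By Lemma 2.4 and Proposition 1.5(ii), $\sigma$ vanishes on $U=X\setminus a^{-1}(Z')$ for some $Z'$ of dimension $\le2i$. A general linear section of $Z$ of codimension $2i+1$ misses $Z'$. So $\theta^{2i+1}$ comes from $H^*_c(U)$, and consequently $\sigma\,\theta^{2i+1}=0$. On the other hand, Lemma 1.2 gives
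$$\int_X\sigma\,\theta^{2i+1}h^{s-3i-1}\ \ge\ \int_T\theta^{2i+1}h^{s-2i-1}\ >\ 0,$$
where the last inequality holds because $\dim a(T)\ge2i+1$. This contradiction proves (3). ∎

*Proof of Theorem C.* Let $k$ be the maximal corank of $f$, so that $\deg f\ge2^k$ by Lemma 1.1. Proposition 2.3 says that $k\ge\min\{m,[\sqrt{n-m}]\}$, which is (i).

For (ii), suppose that $k<[\sqrt{n/2}]$, that is, $n\ge2(k+1)^2$. Proposition 2.5 gives $m<(k+1)^2$. Hence $n-m>(k+1)^2$, and Proposition 2.3 gives $m\le k$.

Finally, if $m=n$, then Proposition 2.5 shows that $n<(k+1)^2+k<(k+2)^2$. So $k\ge[\sqrt n]-1$. ∎

**Example 2.6.** Let $Z$ be any smooth projective variety of dimension $m\le n$, and put $X=Z\times\mathbf P^{n-m}$. Compose a finite map $Z\to\mathbf P^m$ with the multiplication of binary forms $\mathbf P^m\times\mathbf P^{n-m}\to\mathbf P^n$. The resulting covering $X\to\mathbf P^n$ embeds each $\{z\}\times\mathbf P^{n-m}$ linearly, so it has corank $\le m$ everywhere. Thus the inequality $m\le k$ of Proposition 2.3 is sharp. For $Z=\mathbf P^1$ we get a covering of degree $n$ with $b_2(X)=2$, so the hypothesis on Hodge classes in Theorem B cannot be dropped.

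**Remark 2.7.** Three questions remain.

First, under the hypotheses of Proposition 2.1, is $P^j=0$ for all $2k<j\le n-\gamma$? We have shown in general only that these classes are annihilated by $\sigma$.

Second, does Theorem A hold for every variety with large fundamental group?

Third, there is the exponential bound for coverings proposed in [EIL]. By the Remark at the end of §1, a general projection to $\mathbf P^n$ has no point of corank greater than $\sqrt n$. A proof would therefore need something other than Lemma 1.1.

## References.

[AF] A. Andreotti and T. Frankel, *The Lefschetz theorem on hyperplane sections*, Ann. of Math. 69 (1959).

[B] W. Barth, *Transplanting cohomology classes in complex-projective space*, Amer. J. Math. 92 (1970).

[EIL] L. Ein, B. Ilic and R. Lazarsfeld, *A remark on projective embeddings of varieties with non-negative cotangent bundles*, arXiv:math/9810031.

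[EKPR] P. Eyssidieux, L. Katzarkov, T. Pantev and M. Ramachandran, *Linear Shafarevich conjecture*, Ann. of Math. 176 (2012).

[F] W. Fulton, *Intersection Theory*, Springer, 1984.

[FH] W. Fulton and J. Hansen, *A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings*, Ann. of Math. 110 (1979).

[FL1] W. Fulton and R. Lazarsfeld, *On the connectedness of degeneracy loci and special divisors*, Acta Math. 146 (1981).

[FL2] W. Fulton and R. Lazarsfeld, *Connectivity and its applications in algebraic geometry*, Lecture Notes in Math. 862, Springer, 1981.

[GL] T. Gaffney and R. Lazarsfeld, *On the ramification of branched coverings of $\mathbf P^n$*, Invent. Math. 59 (1980).

[H] R. Hartshorne, *Varieties of small codimension in projective space*, Bull. Amer. Math. Soc. 80 (1974).

[KS] M. Kashiwara and P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

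[Kr] H. Kratz, *Compact complex manifolds with numerically effective cotangent bundles*, Doc. Math. 2 (1997).

[L] R. Lazarsfeld, *A Barth-type theorem for branched coverings of projective space*, Math. Ann. 249 (1980).

[MS] L. Maxim and J. Schürmann, *Constructible sheaf complexes in complex geometry and applications*, arXiv:2105.13069.

[W] Y. Wang, *Ramified cover of varieties with nef cotangent bundle*, arXiv:2202.11165.
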